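\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Eigenvalues and Lyapunov exponents of isotropic random matrices in real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a real reductive matrix group with maximal compact subgroup $K$, and let $X\in G$ be a random matrix whose law is invariant under multiplication by $K$. We determine the joint law of the moduli of the eigenvalues of $X$. Their logarithms are obtained by projecting the Gram--Schmidt coordinates of $X$ onto those walls of the root system which absorb an auxiliary Brownian bridge. It follows that the Dedieu--Shub inequality between mean eigenvalue moduli and Lyapunov exponents holds with constant $1$ for every $G$, including the symplectic, pseudo-orthogonal and exceptional groups. The cases of equality are characterized for simple $G$. For split $G$, the probability that a product of $m$ independent factors has all eigenvalues real is shown to be non-decreasing in $m$, and its exponential rate of approach to $1$ is found. Closed forms are given for ${\rm Sp}(2n,\R)$ and ${\rm U}(p,q)$.
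\end{abstract}

\section{Introduction}

Edelman \cite{Ed97} showed that an $N\times N$ real standard Gaussian matrix has only real eigenvalues with probability $2^{-N(N-1)/4}$. Lakshminarayan \cite{La13} observed numerically that for a product
\[
P_m=X_mX_{m-1}\cdots X_1
\]
of independent copies this probability grows with $m$ and tends to $1$. Forrester \cite{Fo14} expressed it as a determinant of Meijer $G$-functions, and deduced the limit. Later works found the Pfaffian structure of the whole spectrum \cite{FI16} and the mean number of real eigenvalues for large $N$ \cite{Si17}, and extended the limit to orthogonally invariant factors \cite{Re19}.

The reason for the limit is that the eigenvalues of a long product separate, at rates given by the Lyapunov exponents $\gamma_1\ge\cdots\ge\gamma_N$. This raises the question of how eigenvalues and Lyapunov exponents are related when no limit is taken. For complex matrices with a unitarily invariant law the answer is known. The moduli $|z_1|\ge\cdots\ge|z_N|$ of the eigenvalues are distributed, as a set, like the diagonal entries in the QR decomposition (see \cite{Ko92} for the Gaussian case and \cite{DS03,KK16} in general). Dedieu and Shub \cite{DS03} proved in this setting that
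\begin{equation}\label{DS}
\E\sum_{i=1}^k\log|z_i(X)|\ \ge\ \gamma_1+\cdots+\gamma_k\qquad(k=1,\dots,N).
\end{equation}
Thus exponential growth of the random product forces exponential growth of the powers of single matrices in the ensemble. The real analogue was asked for in \cite{BPSW01,DS03}; see \cite{Pa25} for a recent survey.

For ${\rm SL}_2(\R)$, (\ref{DS}) is an equality, related to the Herman--Avila--Bochi formula \cite{AB02}. For ${\rm GL}_N(\R)$, Rivin \cite{Ri05} treated $k=1$ up to a dimensional constant. Armentano, Chinta, Sahi and Shub \cite{ACSS22} obtained all $k$, with positive parts taken on both sides and a factor $\binom Nk^{-1}$ on the right. The transfer matrices of Hamiltonian dynamics and of disordered wires lie in other groups, such as ${\rm Sp}(2n,\R)$ and ${\rm U}(p,q)$. There the closest result known to us is Sadel's extension \cite{Sa15} of the Herman--Avila--Bochi formula, which concerns only the sum of all the positive exponents.

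In this paper we treat all real reductive groups at once. The main result, Theorem \ref{T1}, gives the exact law of the eigenvalue moduli for an arbitrary invariant ensemble. One starts with the Gram--Schmidt coordinates of $X$ and joins them by a Brownian bridge to the half-sum of the positive roots. Certain walls of the root system absorb the bridge, and each absorption sends eigenvalues off the real axis. Absorption does not change the mean, and this gives (\ref{DS}) for every group, together with its cases of equality (Theorem \ref{T2}). The group ${\rm GL}_N(\R)$ is one case, but neither its Pfaffian structure nor the classification of simple groups is used in the proofs.

Some ingredients have precedents. Counting fixed points on flag manifolds is the method of \cite{DS03,ACSS22}, and our stratification by attracting fixed points is a real counterpart of a $p$-adic integration formula of Clozel \cite{Cl89}. Proposition \ref{P1} extends the Karlin--McGregor formula \cite{KM59}. In type $A$ it is a form of the ghost particle formula of \'Sniady \cite{Sn26}, and its recursion resembles the wall-crossing rule for discrete series characters \cite{GKM97}. A link between real eigenvalues and annihilating Brownian motions was found, for large Gaussian matrices, by Tribe and Zaboronski \cite{TZ11}.

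\section{The law of the eigenvalue moduli}

\subsection{Setting}

Let $\mathbf G\subset{\rm GL}_N$ be a connected reductive algebraic group over $\R$, stable under transposition, and let $G$ be an open subgroup of $\mathbf G(\R)$. Complex and quaternionic groups are included by viewing them as real groups. Put $K=G\cap{\rm O}(N)$. We use the standard structure theory as in \cite{Kn02}. Haar measures on compact groups have mass $1$.

Fix a maximal abelian subspace $\fa$ of the symmetric matrices in the Lie algebra $\fg$, with inner product a positive multiple of ${\rm Tr}\,hh'$. Let $\Sigma\subset\fa$ be the restricted roots, $\fg_\alpha$ the root spaces, $W$ the Weyl group and $C$ the open positive chamber. Write $h^+$ for the point of $Wh$ in $\bar C$, and set
\[
\rho=\tfrac12\sum_{\alpha>0}(\dim\fg_\alpha)\,\alpha,\qquad \fn=\bigoplus_{\alpha>0}\fg_\alpha,\qquad \cN=\exp\fn .
\]
Let $M$ be the centralizer of $\fa$ in $K$, and $M^0$ its identity component. The group $W$ acts on $M$ through conjugation by representatives in $K$. The choice of representative will not matter, since only class functions on $M$ occur.

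Two vectors in $\fa$ are attached to $g\in G$. The Iwasawa projection $H(g)$ is defined by $g\in Ke^{H(g)}\cN$. For ${\rm GL}_N(\R)$ it lists the logarithms of the diagonal entries in the QR decomposition. The Jordan projection $\lambda(g)\in\bar C$ is defined by requiring that the hyperbolic part of $g$ be conjugate to $e^{\lambda(g)}$. It is continuous in $g$, and the eigenvalues of the symmetric matrix $\lambda(g)$ are the numbers $\log|z_i(g)|$.

Call a random $X\in G$ \emph{isotropic} if its law is invariant under left and right multiplication by $K$, and write $u=H(X)$. We need three classical facts.

(i) For a product of independent isotropic matrices, $H$ is distributed as the sum of the independent vectors $H(X_i)$. This follows from $H(g'g)=H(g'k)+H(g)$ for $g\in ke^{\fa}\cN$.

(ii) If $X$ has a density, then $u$ has a density of the form
\begin{equation}\label{Abel}
e^{\ip\rho h}F(h),\qquad F(wh)=F(h)\quad(w\in W).
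\end{equation}
This is Harish-Chandra's invariance of the Abel transform \cite{He84}.

(iii) Let $V$ be an irreducible rational representation of $\mathbf G(\mathbb C)$, with character $\chi$ and highest restricted weight $\mu$. The $\mu$-weight space $V_\mu$ is irreducible under $M^0$. By the Cartan--Helgason theorem \cite[Thm.~V.4.1]{He84}, $V$ has a non-zero $K$-fixed vector $e$ if and only if $M$ acts trivially on $V_\mu$. In that case $e$ is unique up to a scalar and has a non-zero component in $V_\mu$. (The theorem is usually stated for connected semisimple groups. It extends because $K$ is generated by $M$ and the maximal compact subgroup of the connected semisimple part, and the projection onto $V_\mu$ commutes with $M$.) Put
\[
\tau(\ve)=\int_{M^0}{\rm Tr}(\ve\ve'|V_\mu)\,d\ve'\qquad(\ve\in M).
\]
Then for isotropic $X$ with compact support,
\begin{equation}\label{CH}
\E\,\chi(X)=\Big(\int_M\tau(\ve)\,d\ve\Big)\,\E\,e^{\ip\mu u}.
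\end{equation}
Indeed both sides vanish if there is no fixed vector. Otherwise take $e$ of unit length in a $K$-invariant inner product. The left side is $\E(Xe,e)$, and averaging $(gv,e)=e^{\ip\mu{H(g)}}(v,e)$, $v\in V_\mu$, over $g=X$ gives the right side.

The walls which matter are selected by an element of $M$. For $\ve\in M$, call an indivisible root $\alpha$ (and its wall $\alpha^\perp$) \emph{active} if
\begin{equation}\label{act}
\text{the fixed space of $\Ad(\ve)$ in $\fg_\alpha\oplus\fg_{2\alpha}$ has odd dimension.}
\end{equation}
Let $R_\ve$ be the set of active roots. Condition (\ref{act}) says that $-\Ad(\ve)$ has determinant $-1$ on this space, so $R_\ve$ depends only on the component of $\ve$. Also $R_{w\ve}=wR_\ve$.

The set $R_\ve$ is stable under its own reflections. For if $\alpha$ is active, then $\Ad(\ve)$ fixes some $Z\ne0$ in $\fg_\alpha$ or $\fg_{2\alpha}$. The reflection $s_\alpha$ is represented by $\exp c(Z-Z^T)$ for a suitable $c$, and this element commutes with $\ve$.

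\subsection{Brownian motion absorbed by walls}

Let $R\subset\fa$ be a reduced root system, possibly empty and not necessarily spanning. Let $B$ be a standard Brownian motion or Brownian bridge in $\fa$ on $[0,T]$, started off the walls of $R$. At the first time before $T$ that $B$ meets a wall $\alpha^\perp$, we say that $\alpha$ \emph{absorbs} it, and we replace $R$ by $R\cap\alpha^\perp$. The path itself continues unchanged, and the rule is repeated with the smaller system. Almost surely two walls are never met at the same time, so the rule is well defined.

The absorbing roots $\alpha_1,\dots,\alpha_l$ are mutually orthogonal. Put
\[
U(R)=\alpha_1^\perp\cap\cdots\cap\alpha_l^\perp,
\]
with $U(R)=\fa$ if there is no absorption. For a subspace $U$, let $p_U$ be the orthogonal projection onto $U$, and let $R^U=R\cap U^\perp$. With $R^+$ the roots that are positive at the starting point, define
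\begin{equation}\label{sig}
\sigma(h)=\prod_{\alpha\in R^+:\ \ip\alpha h\ne0}\sgn\ip\alpha h .
\end{equation}

\begin{prop}\label{P1}
Let $B$ be a Brownian motion, and let $\Psi(h,U)$ be bounded, measurable and invariant under the simultaneous action of the reflections of $R$ on $h$ and $U$. Then
\begin{equation}\label{ghost}
\E\,\Psi(B_T,U(R))=\sum_U\E\Big[\Psi(B_T,U)\,\sigma(p_UB_T)\,\one_{U(R^U)=U}\Big],
\end{equation}
where $U$ runs over the intersections of walls of $R$, including $U=\fa$.
\end{prop}

\noindent
Proof. \quad We use induction on $|R|$, the case $R=\emptyset$ being trivial. On the event that no wall is met, only $U=\fa$ contributes to the right side, with $\sigma=1$, and the integrands agree.

Otherwise, condition on the path up to the first time $T_1$ at which it meets a wall $\alpha^\perp$, $\alpha\in R^+$. The root $\alpha$ is simple, so $s_\alpha$ permutes $R^+\setminus\{\alpha\}$.

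Consider first the terms with $U\not\subset\alpha^\perp$. No wall of $R^U$ or of $R^{s_\alpha U}$ has been met by time $T_1$. Reflecting the path in $\alpha^\perp$ after $T_1$ preserves its law and exchanges the terms $U$ and $s_\alpha U$. It leaves $\Psi$ and the indicator unchanged. It reverses $\sigma$, since $\ip\alpha{p_UB_T}\ne0$ almost surely. These terms therefore sum to zero.

For the terms with $U\subset\alpha^\perp$, the root $\alpha$ belongs to $R^U$ and absorbs the path at time $T_1$. Put $R'=R\cap\alpha^\perp$. Such a term can be non-zero only if $U=U'\cap\alpha^\perp$, where $U'=U\oplus\R\alpha$ is an intersection of walls of $R'$. In that case $R^U\cap\alpha^\perp=(R')^{U'}$, and the event $U(R^U)=U$ is the event $U((R')^{U'})=U'$ for the path after $T_1$.

For $h\in\alpha^\perp$, the factors in (\ref{sig}) belonging to $\beta$ and $s_\alpha\beta\neq\beta$ cancel. Hence $\sigma(p_UB_T)$ equals the corresponding sign for $R'$ at $p_{U'}B_T$. The remaining terms thus form the right side of (\ref{ghost}) for the system $R'$, the time $T-T_1$, and the function $\Psi(h,U'\cap\alpha^\perp)$. By induction their sum is the conditional expectation of $\Psi(B_T,U(R))$. \hfill$\square$

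\medskip
From now on $\sigma_\ve$ denotes (\ref{sig}) for $R^+$ the set of positive roots in $R_\ve$.

\subsection{Passage to a Levi subgroup}

The closed chamber $\bar C$ is a disjoint union of relatively open faces $S$. For a given face, let $L$ be its centralizer in $G$, let $\Sigma_L$ be the roots vanishing on $S$, and let $Q=L\cN_Q$ be the standard parabolic subgroup, with Lie algebra $\fq$. The group $L$ is of the same kind as $G$, with the same $\fa$ and $M$. Its objects will carry a subscript $L$.

Normalize the right Haar measure $dq$ on $Q$ so that Haar measure on $G$ is $dk\,dq$ for $g=kq$. If $X$ is isotropic with density $f$, then $f(q)\,dq$ is a probability measure on $Q$. Let $Y$ be the $L$-component of a sample from it. Then $Y$ is isotropic in $L$, and $H_L(Y)$ has the same law as $u$.

\begin{prop}\label{P2}
For every measurable class function $\psi$ on $G$ which is bounded on the support of $f$,
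\begin{equation}\label{Levi}
\E\big[\psi(X)\one_{\lambda(X)\in S}\big]
=\E\big[\psi(Y)\det\big(1-\Ad(Y^{-1})|\fn_Q\big)\one_{\lambda_L(Y)\in S}\big].
\end{equation}
\end{prop}

\noindent
Proof. \quad Let $L^+=\{l\in L:\lambda_L(l)\in S\}$. For $l\in L^+$, the eigenvalues of $\Ad(l)$ have modulus greater than $1$ on $\fn_Q$, equal to $1$ on the Lie algebra of $L$, and less than $1$ on $\fg/\fq$. In particular the determinant in (\ref{Levi}) is positive, and every element of $l\cN_Q$ is conjugate to $l$ under $\cN_Q$.

The map $(k,q)\mapsto kqk^{-1}$ is a bijection from $K\times_{K\cap L}L^+\cN_Q$ onto $\{g:\lambda(g)\in S\}$. To see that it is onto, conjugate $g$ so that its hyperbolic part is $e^{\lambda(g)}$. It then lies in $L^+$, and we use $G=KQ$. It is injective because $\Ad(k)\fq$ is the sum of the generalized eigenspaces of $\Ad(g)$ with eigenvalues of modulus at least $1$.

After right translation to the identity, the differential of this map at $(1,q)$ is $(Z,Z')\mapsto Z-\Ad(q)Z+Z'$. Here $Z$ lies in the Lie algebra of $K$ and $Z'\in\fq$. The differential of $(k,q)\mapsto kq$ is $(Z,Z')\mapsto Z+Z'$. So the Jacobian with respect to $dk\,dq$ is
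\[
\big|\det(1-\Ad(q)|\fg/\fq)\big|=\det\big(1-\Ad(l^{-1})|\fn_Q\big),\qquad q\in l\cN_Q,
\]
since $\fg/\fq$ is dual to $\fn_Q$. A change of variables gives (\ref{Levi}). \hfill$\square$

\medskip
The determinant in (\ref{Levi}) is a virtual character of $L$. This suggests an induction in which the law of $\lambda(X)$ is weighted by an arbitrary character. To control the characters which appear, put
\[
D(\ve,h)=e^{\ip\rho h}\det\big(1-\Ad(\ve e^h)^{-1}|\fn\big)\qquad(\ve\in M,\ h\in\fa).
\]

\begin{prop}\label{P3}
Let $\chi,\mu,\tau$ be as in (iii), and let $x=\mu+\rho$. Then
\begin{equation}\label{Weyl}
\int_{M^0}\chi(\ve\ve'e^h)D(\ve\ve',h)\,d\ve'=\sum_{w\in W}c_w(\ve)\,e^{\ip{wx}h},
\qquad c_w(w\ve)=\sigma_\ve(w^{-1}\rho)\,\tau(\ve).
\end{equation}
\end{prop}

\noindent
Proof. \quad We have $D(\ve,h)^2=|\det(1-\Ad(\ve e^h)|\bigoplus_{\alpha\in\Sigma}\fg_\alpha)|$, which is invariant under $W$. Since $\Ad(\ve)$ is orthogonal, the sign of $D(\ve,h)$ for regular $h$ is $\sigma_\ve(h)$. Counting the active walls which separate two points then gives
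\begin{equation}\label{anti}
D(w\ve,wh)=\sigma_\ve(w^{-1}\rho)\,D(\ve,h).
\end{equation}
The left side of (\ref{Weyl}) obeys the same rule. It is a finite sum of exponentials $e^{\ip\nu h}$, with coefficients depending on $\ve$. The exponent $x$ has coefficient $\tau(\ve)$, and every other exponent is $x$ minus a non-empty sum of positive roots. By (\ref{anti}) the set of exponents which occur is $W$-stable, and it suffices to show that no $\nu\in\bar C$ other than $x$ occurs. Such a $\nu$ would satisfy
\[
|x|^2-|\nu|^2=\ip{x-\nu}{x+\nu}>0 .
\]

For the reverse inequality, let $\mathfrak t$ be a Cartan subalgebra of the Lie algebra of $M$, and order the roots of $\mathbf G$ on $\fa\oplus i\mathfrak t$ compatibly with $C$. The trace form is positive definite on this orthogonal sum. The half-sum of the positive roots is $\delta=\rho+\delta_M$, and the highest weight of $V$ is $\Lambda=\mu+\Lambda_M$, where $\delta_M,\Lambda_M\in i\mathfrak t$ are dominant for $M^0$.

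By Weyl's character formula, $\chi\cdot\det(1-\Ad^{-1}|\fn)$ on $Me^{\fa}$ is a signed sum of irreducible characters with highest weights $\tilde w(\Lambda+\delta)-\delta$, where $\tilde w$ lies in the Weyl group of $\mathbf G(\mathbb C)$. These representations are irreducible under $M^0$, so the average over $M^0$ removes all those on which $M^0$ acts non-trivially. An exponent $\nu$ which survives therefore satisfies $\nu+\delta_M=\tilde w(\Lambda+\delta)$. Hence
\[
|\nu|^2=|x|^2+|\Lambda_M+\delta_M|^2-|\delta_M|^2\ge|x|^2,
\]
which is a contradiction. \hfill$\square$

\subsection{The main formula}

\begin{thm}\label{T1}
Let $X$ be any isotropic random matrix in $G$, and let $u=H(X)$. Let $\ve$ be an independent Haar distributed element of $M$. Given $u$ and $\ve$, let $B$ be a Brownian bridge from $\rho$ to $u$ on $[0,1]$, and put
\[
v=p_{U(R_\ve)}\,u .
\]
Then $\lambda(X)$ has the same law as $v^+$. Moreover, if $\E\log^+\|X^{\pm1}\|<\infty$, then $\E v=\E u$.
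\end{thm}

\noindent
Proof. \quad Until the last step we suppose that $X$ has a continuous density with compact support. For a root system $R\subset\Sigma$ and a point $y$ off its walls, write
\[
I^R_y[\,\cdot\,]=\int_\fa e^{\ip yh}F(h)\,\E\big[\,\cdot\,\big|\,B\text{ is a bridge from $y$ to $h$}\big]\,dh,
\]
where inside the bracket $v$ stands for $p_{U(R)}B_1$. Equivalently, $I_y^R$ is the expectation for Brownian motion started at $y$, with the weight
\begin{equation}\label{tilt}
(2\pi)^{\dim\fa/2}\,e^{|y|^2/2}\,e^{|B_1|^2/2}F(B_1).
\end{equation}
This weight is a bounded $W$-invariant function of $B_1$.

We will prove that for all $\chi,\tau,x$ as in Proposition \ref{P3}, and all bounded measurable $W$-invariant $\varphi$,
\begin{equation}\label{main}
\E\big[\chi(X)\varphi(\lambda(X))\big]=\int_M\tau(\ve)\,I_x^{R_\ve}[\varphi(v)]\,d\ve .
\end{equation}
The trivial character gives the first assertion. The proof of (\ref{main}) is by induction on the rank of $\Sigma$, and treats one face $S$ of $\bar C$ at a time.

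\smallskip
\emph{Step 1: faces with $L\neq G$.} Expand
\[
\chi(l)\det\big(1-\Ad(l^{-1})|\fn_Q\big)=\sum_jn_j\chi_j(l)
\]
into irreducible characters of $L$, with associated data $\mu_j,\tau_j$. We apply Proposition \ref{P2}, and then (\ref{main}) for $L$ with the $W_L$-invariant function $\varphi\one_S$. The active roots of $L$ are $R_\ve\cap\Sigma_L$, and $F_L(h)=e^{\ip{\rho-\rho_L}h}F(h)$. Since $\rho-\rho_L$ is orthogonal to $\Sigma_L$, moving the start of the bridge by this vector does not affect the absorptions. Thus
\begin{equation}\label{s1}
\E\big[\chi(X)\varphi(\lambda(X))\one_{\lambda(X)\in S}\big]
=\sum_jn_j\int_M\tau_j(\ve)\,I_{\mu_j+\rho}^{R_\ve\cap\Sigma_L}[\varphi(v)\one_{v\in S}]\,d\ve .
\end{equation}

On $Me^\fa$ we have $\chi D=e^{\ip{\rho-\rho_L}h}\sum_jn_j\chi_jD_L$. Apply Proposition \ref{P3} to $G$ on the left and to $L$ on the right, and keep the exponents which are dominant for $\Sigma_L$. This gives
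\[
\sum_jn_j\tau_j(\ve)\,e^{\ip{\mu_j+\rho}h}=\sum_{w\in W^S}c_w(\ve)\,e^{\ip{wx}h},
\]
where $W^S$ is the set of $w$ for which $wx$ is dominant for $\Sigma_L$. So (\ref{s1}) equals
\[
\sum_{w\in W^S}\int_Mc_w(\ve)\,I_{wx}^{R_\ve\cap\Sigma_L}[\varphi(v)\one_{v\in S}]\,d\ve .
\]
In each term replace $\ve$ by $w\ve$ and $B$ by $wB$. By (\ref{Weyl}), the result is
\begin{equation}\label{s2}
\int_M\tau(\ve)\sum_{w\in W^S}\sigma_\ve(w^{-1}\rho)\,
I_x^{R_\ve\cap w^{-1}\Sigma_L}\big[\varphi(v)\one_{v\in w^{-1}S}\big]\,d\ve .
\end{equation}

As $w$ runs over $W^S$, the set $S'=w^{-1}S$ runs once over the $W$-translates of $S$, and $w^{-1}\Sigma_L$ consists of the roots vanishing on $S'$. A positive root which vanishes on $S'$ is positive at $w^{-1}\rho$, by the definition of $W^S$. Any other root has the same sign at $w^{-1}\rho$ as on $S'$. Hence $\sigma_\ve(w^{-1}\rho)=\sigma_\ve(v)$ when $v\in S'$.

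Next, for each intersection $U$ of walls, $p_UB_1$ has a density on $U$. It therefore lies almost surely in a translate of a face which is open in $U$. In the term $w$ of (\ref{s2}) the final subspace contains $S'$, so on the event $v\in S'$ it is almost surely the span of $S'$. Grouping the translates $S'$ by their span, the sum in (\ref{s2}) becomes
\[
\sum_UI_x^{R_\ve^U}\big[\varphi(v)\one_{v\in WS}\,\sigma_\ve(v)\,\one_{U(R_\ve^U)=U}\big].
\]
By Proposition \ref{P1} and (\ref{tilt}), this is $I_x^{R_\ve}[\varphi(v)\one_{v\in WS}]$. We have proved (\ref{main}) for all $\varphi$ which vanish on the smallest face $S_0=\Sigma^\perp$.

\smallskip
\emph{Step 2: the smallest face.} Let $p_0$ be the projection onto $S_0$. The map $p_0\circ H=p_0\circ\lambda$ is a homomorphism on $G$ which is trivial on $K$, and $p_0v=p_0B_1$. Apply (\ref{CH}) to the law of $X$ weighted by $\varphi(p_0u)$, which is an isotropic signed measure. This gives (\ref{main}) for the function $\varphi\circ p_0$. Since $\varphi-\varphi\circ p_0$ vanishes on $S_0$, Step 1 now gives (\ref{main}) for $\varphi$. If $\Sigma$ is empty then only Step 2 is needed, and this starts the induction.

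\smallskip
\emph{Step 3: the mean.} We have $u-v=\sum_j\ip u{\alpha_j}\alpha_j/|\alpha_j|^2$, the sum being over the absorbing roots. Reflect the path in $\alpha_j^\perp$ after the $j$th absorption. This preserves Wiener measure and the weight (\ref{tilt}). It also preserves the sequence of absorbing roots, because the roots which remain are orthogonal to $\alpha_j$. It reverses $\ip u{\alpha_j}$. Each term therefore has mean zero.

\smallskip
\emph{Step 4: arbitrary laws.} Every isotropic law is a mixture of the laws of $kAk'$, with $A$ fixed and $k,k'$ independent and Haar distributed. Both assertions are linear in the law, and $|v|\le|u|$, so we may take $X=kAk'$. Let $Z_\eta$ be independent of $X$ and isotropic, with a continuous density supported within distance $\eta$ of $K$. The theorem holds for $Z_\eta X$. As $\eta\to0$ we have $\lambda(Z_\eta X)\to\lambda(X)$ and $u_\eta=H(Z_\eta X)\to u$, boundedly. The path $B_t+t(u_\eta-u)$ is a bridge from $\rho$ to $u_\eta$.

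It remains to check that $U(R_\ve)$ is almost surely unchanged by a small enough uniform perturbation of $B$. Before time $1$ the bridge meets walls one at a time, and at each absorption it crosses the wall immediately. If $\ip\alpha u=0$, then the zeros of $\ip\alpha{B_t}$ accumulate at $t=1$, so $\alpha$ cannot remain in the final system. The roots which do remain are thus bounded away from zero along the whole path. These properties show that all nearby paths have the same sequence of absorbing roots. \hfill$\square$

\section{Lyapunov exponents and real eigenvalues}

\subsection{The Dedieu--Shub inequality}

Suppose that $X$ is isotropic with $\E\log^+\|X^{\pm1}\|<\infty$, and put $\gamma=\E u$. We recall why the eigenvalues of the matrix $\gamma$ are the Lyapunov exponents of $P_m$. Write $P_m=ke^{a_m}k'$ with $a_m\in\bar C$, and with $k'$ Haar distributed and independent of $a_m$. Almost surely $k'\in\bar nMe^b\cN$ for some $\bar n\in\cN^T$ and $b\in\fa$, and then
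\[
H(P_m)-a_m=H(e^{a_m}\bar ne^{-a_m})+b .
\]
The right side is bounded in terms of $k'$ alone. By (i) and the law of large numbers, $a_m/m\to\gamma$ in probability.

If the law of $X$ is only left $K$-invariant, then $Xk$ is isotropic. It has the same eigenvalue law and the same Lyapunov exponents as $X$, and we define $\gamma$ through it.

\begin{thm}\label{T2}
Let the law of $X\in G$ be invariant under left multiplication by $K$, with $\E\log^+\|X^{\pm1}\|<\infty$.

\noindent
{\rm(a)} For every convex $W$-invariant function $\Phi$ on $\fa$ we have $\E\,\Phi(\lambda(X))\ge\Phi(\gamma)$. In particular (\ref{DS}) holds for all $k$.

\noindent
{\rm(b)} Suppose that $\fg$ is simple and $\Pr(X\notin K)>0$. Let $\alpha$ be a simple restricted root, and let $\omega\in\bar C$ be a non-zero vector orthogonal to the other simple roots. Then
\begin{equation}\label{eq}
\E\ip\omega{\lambda(X)}\ge\ip\omega\gamma,
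\end{equation}
with equality if and only if $\alpha$ is active for every $\ve\in M$.
\end{thm}

\noindent
Proof. \quad We may assume that $X$ is isotropic. By Theorem \ref{T1} and Jensen's inequality,
\[
\E\,\Phi(\lambda(X))=\E\,\Phi(v)\ge\Phi(\E v)=\Phi(\gamma).
\]
The sum of the $k$ largest eigenvalues of $h\in\fa$ is convex and $W$-invariant, which gives (\ref{DS}).

For (b), the difference of the two sides of (\ref{eq}) is the mean of $\ip\omega{v^+-v}\ge0$. Suppose first that $\alpha\notin R_\ve$ for some $\ve$. By Kostant's convexity theorem \cite{Ko73}, $H(e^aK)$ is the convex hull of $Wa$. For $a\neq0$ this is a $W$-invariant set with non-empty interior, since $\Sigma$ is irreducible. So $u\in s_\alpha C$ with positive probability. The chambers $C$ and $s_\alpha C$ lie in the same chamber of $R_\ve$, and with positive probability the bridge stays in that chamber. Then $v=u$ and $\ip\omega{v^+-v}=\ip\omega{s_\alpha u-u}>0$, so (\ref{eq}) is strict.

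Suppose next that $\alpha$ is always active. The same is then true of all its $W$-conjugates. For $\beta\in\Sigma$, the image of $-1$ under the homomorphism ${\rm SL}_2(\R)\to G$ attached to $\beta$ lies in $M$. It acts on $\fg_\alpha$ by $(-1)^{\ip\alpha{\beta^\vee}}$, where $\beta^\vee=2\beta/|\beta|^2$. If $2\alpha\notin\Sigma$, condition (\ref{act}) thus forces $\ip\alpha{\beta^\vee}$ to be even for all $\beta$. If $2\alpha\in\Sigma$, then $\ip{2\alpha}{\beta^\vee}$ is even for all $\beta$. In either case the $W$-conjugates of $\alpha$ are pairwise orthogonal or proportional.

By irreducibility these conjugates give coordinates $h_1,\dots,h_r$ on $\fa$ in which $W$ is the group of all signed permutations. We can arrange that $C=\{h_1>\cdots>h_r>0\}$, and then $\omega$ is a multiple of $(1,\dots,1)$. All the walls $h_i=0$ are active. If $h_i=h_j$ is active then so is $h_i=-h_j$, by reflection in $h_j=0$.

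Now follow the projection of $B$ onto the intersection of the walls which have absorbed it so far. Its coordinates start positive, and at every stage each of them has one of three forms:
\begin{itemize}
\item $B_i$, with the wall $h_i=0$ still present;
\item $(B_i+B_j)/2$, with the wall $h_i=-h_j$ still present;
\item $0$.
\end{itemize}
No coordinate can become negative. Hence all $v_i\ge0$, and $\ip\omega v=\ip\omega{v^+}$. \hfill$\square$

\subsection{The probability of all eigenvalues real}

Let $X$ be isotropic with a density, and put $p(X)=\Pr(\lambda(X)\in C)$. When $G$ is split, as are ${\rm GL}_N(\R)$ and ${\rm Sp}(2n,\R)$, this is the probability that all eigenvalues are real. Indeed $\lambda(X)\in C$ implies that $X$ is conjugate into $Me^\fa$, and for split $G$ the elements of $M$ have order at most $2$. Conversely $X^2$ is almost surely regular semisimple, and it is hyperbolic if the eigenvalues of $X$ are real.

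\begin{prop}\label{P4}
We have
\begin{equation}\label{p}
p(X)=\int_M\E\,\sigma_\ve(u)\,d\ve .
\end{equation}
If $X'$ is independent of $X$ and isotropic with a density, then $p(X'X)\ge p(X)$. Furthermore, for independent copies of $X$, and provided some root is active for some $\ve$,
\begin{equation}\label{rate}
\lim_{m\to\infty}\big(1-p(P_m)\big)^{1/m}
=\max_\alpha\ \E\exp\Big(-\frac{\ip\rho\alpha\ip\alpha u}{|\alpha|^2}\Big)<1 .
\end{equation}
The maximum is over the positive roots in $\bigcup_\ve R_\ve$. No moment condition is needed.
\end{prop}

\noindent
Proof. \quad Let $\bar D(\ve,h)=\sum_wc_w(\ve)e^{\ip{w\rho}h}$ be the average (\ref{Weyl}) for the trivial character. Proposition \ref{P2} with $S=C$, together with (\ref{anti}), gives
\[
p(X)=\int_CF(h)\int_M\bar D(\ve,h)\,d\ve\,dh=\frac1{|W|}\int_\fa F(h)\int_M|\bar D(\ve,h)|\,d\ve\,dh .
\]
In the first expression, substitute $\ve\mapsto w\ve$ and $h\mapsto wh$ in the term $w$. This yields (\ref{p}).

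By (i), the function $F$ for $X'X$ is the convolution $F*F'$. By (\ref{Abel}), $\int F'(h')e^{\ip{w\rho}{h'}}dh'=1$ for every $w$. Therefore
\[
\int F'(h')\,|\bar D(\ve,h+h')|\,dh'\ge\Big|\int F'(h')\,\bar D(\ve,h+h')\,dh'\Big|=|\bar D(\ve,h)|,
\]
and the second expression for $p$ gives the monotonicity.

By Theorem \ref{T1}, $1-p(P_m)$ is the probability that the bridge meets an active wall. By (\ref{tilt}) and the reflection principle, it meets a given wall $\alpha^\perp$, $\alpha>0$, with probability $2\Pr(\ip\alpha{H(P_m)}<0)$. So $1-p(P_m)$ lies between two constant multiples of the largest of these probabilities, taken over the roots in (\ref{rate}).

By (i) and Cram\'er's theorem, the $m$th root of $\Pr(\ip\alpha{H(P_m)}<0)$ tends to $\inf_{s\ge0}\E e^{-s\ip\alpha u}$. By (\ref{Abel}) this function of $s$ is symmetric about $s_0=\ip\rho\alpha/|\alpha|^2$. It equals $1$ at $0$ and at $2s_0$, and is strictly convex in between. The infimum is thus attained at $s_0$ and is less than $1$. \hfill$\square$

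\subsection{Evaluations}

For complex groups and for ${\rm GL}_N(\mathbb H)$, the group $M$ is connected and all multiplicities are even. No wall is active, and $\lambda(X)$ is distributed as $u^+$. This recovers the result for ${\rm GL}_N(\mathbb C)$ recalled in the Introduction.

For ${\rm GL}_N(\R)$ we have $M=\{\pm1\}^N$, and $h_i=h_j$ is active when $\ve_i=\ve_j$. For $N$ even and distinct $t_i$,
\begin{equation}\label{det}
2^{-N}\sum_\ve\prod_{i<j:\ \ve_i=\ve_j}\sgn(t_i-t_j)=\det\big[\one_{t_{2j-1}>t_{2k}}\big]_{j,k=1,\dots,N/2}.
\end{equation}
To see this, put $y_i=\ve_ie^{t_i}$. The product is the Pfaffian of the matrix $[\ve_i^{N-i}\ve_j^{N-j}\sgn(y_i-y_j)]$, which can be averaged entry by entry. The average is $\one_{t_i>t_j}$ for $i$ odd and $j$ even, and is $0$ for $i,j$ of equal parity.

For Gaussian products the coordinates $u_i$ are independent. Then (\ref{p}) and (\ref{det}) give $p=\det[\Pr(u_{2j-1}>u_{2k})]$, which is the determinant of \cite{Fo14}. For $N=2$ the limit (\ref{rate}) equals $\Gamma(3/4)^2/\sqrt\pi=0.847\ldots$, consistent with the slowly increasing ratios near $0.82$ reported there.

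For the groups of transfer matrices, a natural ensemble is the heat kernel on $G/K$ at time $t$, which underlies the DMPK theory of disordered wires \cite{Be97}. For it, $u$ is Gaussian with mean $t\rho$ and covariance $t$ times the identity. A product of $m$ copies is the same ensemble at time $mt$. We scale the inner product so that the standard coordinates $h_i$ below are orthonormal.

For ${\rm Sp}(2n,\R)$ we have $M=\{\pm1\}^n$ and $\rho_i=n+1-i$. The walls $h_i=0$ are always active, while $h_i=\pm h_j$ are active when $\ve_i=\ve_j$. Apply (\ref{det}) with $t_i=|u_i|$. For $n$ even, the probability that all $2n$ eigenvalues are real in the heat kernel ensemble is
\[
\det\Big[\E\big(\sgn(u_{2j-1}u_{2k})\,\one_{|u_{2j-1}|>|u_{2k}|}\big)\Big]_{j,k=1,\dots,n/2},
\]
where the $u_i$ are independent normal variables with mean $t\rho_i$ and variance $t$.

For ${\rm U}(p,q)$ with $p\ge q$, the group $M$ is connected and $\rho_i=p+q+1-2i$. Only the walls $h_i=0$ are active, so the coordinates are absorbed separately. In the heat kernel ensemble, the number of eigenvalues outside the unit circle is therefore a sum of $q$ independent Bernoulli variables with means ${\rm erf}(\rho_i\sqrt{t/2})$. In particular
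\[
\Pr(\text{all eigenvalues lie on the unit circle})=\prod_{i=1}^q{\rm erfc}\Big((p+q+1-2i)\sqrt{t/2}\Big).
\]

Finally, the criterion in Theorem \ref{T2}(b) is met by the last simple root of ${\rm Sp}(2n,\R)$ and of ${\rm SU}(p,q)$, by the descriptions just given. It is also met by the last simple root of ${\rm Sp}(p,q)$ and of ${\rm SO}_0(2k,1)$. For these two families $M$ is connected, and the total multiplicities are the odd numbers $4(p-q)+3$ and $2k-1$ respectively. In all four families, every law as in Theorem \ref{T2} thus satisfies
\[
\E\sum_i\log^+|z_i(X)|=\sum_i\max(\gamma_i,0).
\]
For the first two families this is an identity of the kind found in \cite{AB02,Sa15}, whose proofs use the circle in the centre of $K$. For ${\rm Sp}(p,q)$, and for ${\rm SO}_0(2k,1)$ with $k\ge2$, there is no such circle.

\end{document}
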